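\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hscale=0.7,vscale=0.75,centering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cR}{\mathcal R}
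\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\can}{\mathrm{can}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\Jac}{\mathrm{Jac}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\ecodim}{ecodim}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On the local dimension of arc spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14E18; Secondary 14B05, 14E30.}
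\keywords{Arc space, stable point, Krull dimension, log discrepancy, minimal model.}

\begin{abstract}
Given a variety $X$ in characteristic zero, with arbitrary singularities, we prove that the Krull dimension of the arc space $X_\infty$ at the maximal divisorial arc of a valuation $v$ computes the log discrepancy of $v$ on a minimal model over $X$. The two numbers differ by an amount bounded in terms of $X$ alone, and they are equal whenever $v$ is divisible by a fixed integer. The same holds after completion, and there is a formula at every stable point. As applications, we determine up to a bounded error the embedding codimension of the Drinfeld--Grinberg--Kazhdan model of every nondegenerate arc, and we characterize terminal valuations and canonical singularities by Krull dimension. The proof combines an index formula for derivations on formal neighborhoods in $X_\infty$ with a description of klt singularities as those on which every nondegenerate arc, after reparametrization, deforms to a disc missing the singular locus.
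\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dimension at stable points}

Let $X$ be a variety over an algebraically closed field $k$ of characteristic zero. Each divisorial valuation $v$ on $X$ determines a point $\alpha_v$ of the arc space $X_\infty$, the generic arc among those inducing $v$. If $X$ is smooth, then by \cite{ELM04}
\[
\dim \cO_{X_\infty,\alpha_v}=a_v(X),
\]
where $a_v(X)$ is the log discrepancy of $v$. What does the left-hand side measure when $X$ is singular?

The known estimates involve the Mather and Mather--Jacobian log discrepancies $\hat a_v(X)$ and $a^{\mathrm{MJ}}_v(X)$. They read
\[
a^{\mathrm{MJ}}_v(X)\le \dim \hO_{X_\infty,\alpha_v}
\qquad\text{and}\qquad
\dim \cO_{X_\infty,\alpha_v}\le \edim \cO_{X_\infty,\alpha_v}=\hat a_v(X);
\]
see \cite{MR18,dFD20,CdFD24}. The gap between the two bounds is $v(\Jac_X)$, which grows linearly with $v$. The dimension of the completion is known for toric valuations on toric varieties \cite{Reg23,BMCS22}, and the lack of a general formula is pointed out by Chiu, de Fernex and Docampo in \cite{CdFD24}.

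We show that the answer comes from the minimal model program. Denote by $X^\can\to X$ the relative canonical model of a resolution of $X$. Every relative minimal model over $X$ is crepant over $X^\can$, so it has the same log discrepancies. We state the result for arbitrary stable points, of which the points $\alpha_v$ are the main examples.

\begin{introtheorem}[Theorem~\ref{t:main}]\label{ti:main}
For every variety $X$ there are integers $N\ge1$ and $C\ge0$ with the following property. Let $\alpha\in X_\infty$ be a stable point not centered at the generic point of $X$, let $v$ be its valuation, and let $c=\codim(\alpha,\alpha_v)$. Then
\[
c+a_v(X^\can)-C\le \dim\hO_{X_\infty,\alpha}\le\dim\cO_{X_\infty,\alpha}\le c+a_v(X^\can).
\]
If $v$ takes values in $N\Z$, then
\[
\dim\hO_{X_\infty,\alpha}=\dim\cO_{X_\infty,\alpha}=c+a_v(X^\can).
\]
\end{introtheorem}

In particular, for every divisorial valuation $v$,
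\[
a_v(X^\can)=\tfrac1N\dim\cO_{X_\infty,\alpha_{Nv}}.
\]
Thus the discrepancies of the minimal model can be read from the Zariski topology of the arc space, although $X$ need not be normal or $\Q$-Gorenstein. Some divisibility is necessary, as log discrepancies are not always integers (Example~\ref{e:veronese}).

\begin{introcorollary}[Corollary~\ref{c:char}]\label{ci:char}
Let $X$ be a quasi-projective variety.
\begin{enumerate}
\item A prime divisor $E$ over $X$ appears on a relative minimal model if and only if $\dim\cO_{X_\infty,\alpha_{q\ord_E}}=q$ for all $q\ge1$.
\item If $X$ is normal and $\Q$-Gorenstein, then it has canonical singularities if and only if $\dim\cO_{X_\infty,\alpha_v}\le a_v(X)$ for all $v$.
\end{enumerate}
\end{introcorollary}

The case $q=1$ of the `only if' part of (1) is in essence the theorem of de Fernex and Docampo that terminal valuations are Nash valuations \cite{dFD16}. The converse says that multiples of $\ord_E$ detect exactly when $E$ fails to be terminal.

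\subsection{Formal models}

By the theorem of Drinfeld, Grinberg and Kazhdan \cite{GK00,Dri02}, the formal neighborhood of $X_\infty$ at a nondegenerate $k$-rational arc $\alpha$ is the product of a finite dimensional formal model and an infinite dimensional formal disc. All models of $\alpha$ have the same embedding codimension, equal to that of $\cO_{X_\infty,\alpha}$, and this number is bounded by an order of vanishing of the Jacobian ideal \cite{CdFD22}. How the models reflect the singularities of $X$ is a basic open problem; see \cite{Chi25}. Theorem~\ref{ti:main} identifies what their embedding codimension measures.

Let $\pi\colon Y\to X$ be a resolution which factors through $X^\can$ and is an isomorphism over $X_\sm$. For a nondegenerate arc $\alpha$, set
\[
\nu(\alpha):=\ord_\alpha(\Jac_\pi)-\ord_\alpha(K_{Y/X^\can}).
\]

\begin{introtheorem}[Theorem~\ref{t:ecodim}]\label{ti:ecodim}
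There are integers $N$ and $C$, depending only on $X$, such that every nondegenerate arc $\alpha\in X_\infty(k)$ satisfies
\[
\nu(\alpha)\le\ecodim\cO_{X_\infty,\alpha}\le\nu(\alpha)+C
\qquad\text{and}\qquad
\ecodim\cO_{X_\infty,\alpha(t^N)}=N\nu(\alpha).
\]
\end{introtheorem}

\subsection{Smoothing arcs}

The lower bound in Theorem~\ref{ti:main} requires producing many deformations of an arc. Call an arc \emph{smoothable} if, after extending its field of definition $K$, it is the restriction to $s=0$ of a morphism $\Spec K[[s,t]]\to X$ which sends the complement of the closed point into $X_\sm$.

\begin{introtheorem}[Theorem~\ref{t:klt}]\label{ti:klt}
A normal $\Q$-Gorenstein variety $X$ is klt if and only if there is $N\ge1$ such that $\alpha(t^N)$ is smoothable for every nondegenerate arc $\alpha$. In this case, $\Spec\hO_{X_\infty,\alpha_{Nv}}$ has an irreducible component of dimension $Na_v(X)$ for every divisorial valuation $v$.
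\end{introtheorem}

For toric valuations on toric varieties, Reguera had already recovered the log discrepancy from the components of these formal neighborhoods \cite{Reg23}.

\subsection{Closing remarks}

The proof has two parts. In Section~\ref{s:der} we project $X$ to an affine space, as in \cite{CdFD24}, and express the dimension of an irreducible subset of a formal neighborhood as an index of its module of derivations. This gives the upper bound, and reduces the lower bound to smoothing arcs on $X^\can$. In Sections~\ref{s:defect} and~\ref{s:klt} we construct the smoothings.

The second part rests on Z.~Xu's recent theorem that the smooth locus of a klt Fano variety contains a free rational curve \cite{Xu26}, which is due to Keel and McKernan in dimension two \cite{KM99}. Descending from a log resolution along a minimal model program is also the strategy of \cite{Xu26}, there for complete curves. The passage from Fano varieties to klt singularities through plt blow-ups follows the pattern of \cite{Xu14}. We do not obtain an effective value for $N$, and we do not treat positive characteristic.

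\section{Preliminaries on arcs and wedges}

\subsection{Stable points}

Throughout, $X$ is a variety of dimension $n$ over an algebraically closed field $k$ of characteristic zero, and $\fs$ is the radical ideal of $\Sing X$. An arc $\alpha\colon\Spec K[[t]]\to X$ has center $\alpha(0)$ and generic point $\alpha(\eta)$. It is \emph{nondegenerate} if $\alpha(\eta)\in X_\sm$. It is \emph{dominant} if $\alpha(\eta)$ is the generic point of $X$, and then it defines a valuation $v_\alpha$ of $k(X)$. If $Y\to X$ is proper and an isomorphism over $\alpha(\eta)$, we write $\alpha_Y$ for the lift of $\alpha$, and use $\ord_\alpha$ also for ideals and $\Q$-divisors on $Y$.

A divisorial valuation is one of the form $v=q\ord_E$, with $q\ge1$ and $E$ a prime divisor on a resolution $Y$. When $X$ is normal and $\Q$-Gorenstein, $a_v(X)=q(1+\ord_EK_{Y/X})$.

A point of $X_\infty$ is \emph{stable} if it is nondegenerate and is the generic point of a constructible set. We abbreviate $\cO_\alpha=\cO_{X_\infty,\alpha}$ and $e(\alpha)=\edim\cO_\alpha$, and write $\fm_\alpha$ and $k_\alpha$ for the maximal ideal and residue field. The following facts are contained in Theorems 4.3, 8.5, 9.3, 10.1, 11.5 and Corollary 9.5 of \cite{CdFD24}; several go back to \cite{Reg06,Reg09,dFD20}.

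\begin{theorem}\label{t:stable}
Let $\alpha\in X_\infty$ be a stable point.
\begin{enumerate}
\item The arc $\alpha$ is dominant, its generizations are stable, $\fm_\alpha$ is finitely generated, and $\dim\cO_\alpha<\infty$. In particular, $\hO_\alpha$ is Noetherian with maximal ideal $\fm_\alpha\hO_\alpha$.
\item If $f\colon X\to X'$ is dominant and generically finite, then $\beta=f_\infty(\alpha)$ is stable, $k_\alpha/k_\beta$ is finite, and $\fm_\beta$ spans $\fm_\alpha/\fm_\alpha^2$. If $X$ is smooth, then $e(\beta)=e(\alpha)+\ord_\alpha(\Jac_f)$.
\item If $Y\to X$ is proper and birational, then $\alpha_Y$ is stable. If $Y$ is smooth and $\alpha(0)$ is not the generic point, then $v=v_\alpha$ is divisorial and $e(\alpha_Y)=\codim(\alpha,\alpha_v)+a_v(Y)$.
\end{enumerate}
\end{theorem}

The relative canonical model $X^\can\to X$ exists by \cite{BCHM10}; see \cite[Theorem~1.31]{Kol13}. It is projective and birational, it is an isomorphism over $X_\sm$, the variety $X^\can$ has canonical singularities, and $K_{X^\can}$ is ample over $X$. Given a resolution $Y\to X^\can$ and a stable point $\alpha$, we set
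\begin{equation}\label{eq:lambda}
\lambda(\alpha):=e(\alpha_Y)+\ord_\alpha(K_{Y/X^\can})\ge0 .
\end{equation}
By Theorem~\ref{t:stable}, this is independent of $Y$, and it equals $\codim(\alpha,\alpha_v)+a_v(X^\can)$ when $v=v_\alpha$ is nontrivial.

\subsection{Discs and their germs}

Let $S$ be a complete Noetherian local $k$-domain with fraction field $F$. A monic polynomial in $S[t]$ is \emph{distinguished} if it reduces to a power of $t$ over the residue field. If $a\in\bar F$ is a root of a distinguished polynomial $q$, Weierstrass division gives maps $S[[t]]\to S[t]/(q^j)\to\bar F[t]/(t-a)^j$, and hence a Taylor expansion
\[
\tau_a\colon S[[t]]\to\bar F[[t-a]].
\]
Sums over $a$ will always range over all such roots. A derivation $\partial$ of $S$ acts on $S[[t]]$ coefficientwise. It also extends to $\bar F$, and then continuously to $\bar F[[t-a]]$ by the rule $\partial t=0$. The map $\tau_a$ commutes with these actions.

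A finitely generated $S[[t]]$-module $M$ killed by a distinguished polynomial is finite over $S$, and
\begin{equation}\label{eq:rank}
\rk_SM=\sum_a\dim_{\bar F}\bigl(M\otimes_{\tau_a}\bar F[[t-a]]\bigr).
\end{equation}

A morphism $\gamma\colon\Spec S[[t]]\to X$ has a \emph{special arc} $\alpha$, its restriction over the residue field of $S$. It also has a \emph{germ} $\gamma_a$ at each $a$, the $\bar F$-valued arc obtained by composing with $\tau_a$. If $g\in\cO_{X,\alpha(0)}$ has finite order along $\alpha$, then Weierstrass preparation gives
\begin{equation}\label{eq:count}
\sum_a\ord_{\gamma_a}(g)=\ord_\alpha(g).
\end{equation}
Hence the germs are nondegenerate, or dominant, if $\alpha$ is. In the dominant case \eqref{eq:count} holds for all $g\in k(X)^\times$.

\begin{definition}
A \emph{wedge deforming} a nondegenerate arc $\alpha$ is a morphism $\Phi\colon\Spec K[[s,t]]\to X$ whose restriction to $s=0$ is obtained from $\alpha$ by a field extension. Taking $S=K[[s]]$, we define the \emph{contact} of $\Phi$ and the \emph{defect} of $\alpha$ by
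\[
\ct(\Phi):=\sum_a\ord_{\Phi_a}(\fs),\qquad\delta(\alpha):=\min_\Phi\ct(\Phi).
\]
\end{definition}

The defect does not change under field extensions, or when $X$ is replaced by a neighborhood of $\alpha(0)$. The constant wedge shows that $\delta(\alpha)\le\ord_\alpha(\fs)$. An arc is smoothable exactly when its defect is zero.

\section{Derivations on formal neighborhoods}\label{s:der}

In this section we measure irreducible subsets of a formal neighborhood by the derivations they carry. The computation may be seen as a dual of the study of cotangent maps in \cite[Section~4]{CdFD24}.

We assume that $X$ is affine, and fix a dominant morphism $f=(x_1,\dots,x_n)\colon X\to\A^n$. Let $\alpha\in X_\infty$ be stable and let $\beta=f_\infty(\alpha)$. Let $S$ be the quotient of $\hO_\alpha$ by a prime ideal. The map $\Spec S\to X_\infty$ corresponds to a morphism $\gamma\colon\Spec S[[t]]\to X$ with special arc $\alpha$, and we consider the $S$-linear map
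\[
\theta\colon\Der_k(S)\to S[[t]]^n,\qquad
\partial\mapsto\bigl(\partial\gamma^\sharp(x_1),\dots,\partial\gamma^\sharp(x_n)\bigr).
\]

\begin{theorem}\label{t:index}
We have $\rk_S(\coker\theta)=e(\beta)-\dim S$.
\end{theorem}

\begin{proof}
We first check that $\theta$ is injective. If $\theta(\partial)=0$, then $\partial\circ\gamma^\sharp$ is a derivation $\cO(X)\to S[[t]]$ vanishing on $k[x_1,\dots,x_n]$. It is zero, because $\gamma^\sharp$ is injective, $S[[t]]$ is a domain, and $f$ is generically \'etale. Thus $\partial$ kills the image of $\cO_\alpha$. This image is dense in $S$ and derivations are continuous, so $\partial=0$.

Write $(\A^n)_\infty=\Spec k[x_{ij}]$, where $x_{ij}$ is the coefficient of $t^j$ in $x_i$. Since $\beta$ is stable, its ideal is extended from a prime of height $e(\beta)$ in finitely many variables. We can therefore divide the variables into a set $I$ with $e(\beta)$ elements and a transcendence basis $B$ of $k_\beta$ over $k$. As $k_\alpha/k_\beta$ is finite, the subfield $k(B)\subset S$ lies in a coefficient field $\kappa$ which is algebraic over it.

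Let $d=\dim S$, and choose parameters so that $S$ is finite over $S_0=\kappa[[z_1,\dots,z_d]]$. Any assignment of values in $S$ to the elements of $B$ and to the $z_l$ extends uniquely to a $k$-derivation $\partial\colon S_0\to S$, and then uniquely to a derivation of the fraction field of $S$. If $u_1,\dots,u_p$ generate $S$ over $S_0$, with minimal polynomials $m_l\in S_0[T]$, then $m_l'(u_l)\,\partial u_l\in S$. Hence $b=\prod m_l'(u_l)\ne0$ has the property that $b\partial\in\Der_k(S)$ for all such $\partial$.

Now decompose $S[[t]]^n=S^I\times S^B$. We have shown that the second component $\Der_k(S)\to S^B$ of $\theta$ has cokernel killed by $b$, and that its kernel $\Der_\kappa(S)$ has rank $d$. This kernel injects into $S^I$. So $\coker\theta$ has rank $|I|-d$.
\end{proof}

We estimate this rank using pluricanonical forms. Fix a resolution $Y\to X$. For a nonzero rational $r$-canonical form $\omega$, put $D_\omega=\frac1r\dv_Y(\omega)$ and
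\[
w_\omega(\alpha):=e(\alpha_Y)+\ord_\alpha(D_\omega).
\]
On maximal divisorial arcs this is, up to normalization, the weight function of \cite{MN15}. Write $\omega=g\,(dx_1\wedge\dots\wedge dx_n)^{r}$, and let $J$ be the ramification divisor of $Y\to\A^n$. Then $D_\omega=J+\frac1r\dv(g)$, and Theorem~\ref{t:stable}(2) gives
\begin{equation}\label{eq:weight}
w_\omega(\alpha)=e(\beta)+\tfrac1r\ord_\alpha(g).
\end{equation}

\begin{proposition}\label{p:upper}
If $\alpha'\in X_\infty$ is the image of the generic point of $\Spec S$, then
\[
\dim S\le w_\omega(\alpha)-w_\omega(\alpha')-\sum_{a\ne0}\ord_{\gamma_a}(D_\omega).
\]
\end{proposition}

\begin{proof}
The point $\alpha'$ is stable, and it is the point defined by the germ $\gamma_0$. Set $\beta'=f_\infty(\alpha')$. By \eqref{eq:count}, only finitely many germs meet $J$. Let $\mathcal A$ consist of $0$ and the corresponding roots $a$. For every $L$, Taylor expansion gives a map
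\[
S[[t]]^n\otimes_S\bar F\to\prod_{a\in\mathcal A}\bigl(\bar F[t]/(t-a)^L\bigr)^n,
\]
which is surjective by the Chinese remainder theorem. Take $L$ large. We bound the image of $\theta$ in each factor.

Suppose $a\neq0$. The germ $\gamma_a$ lifts to $Y$. For $\partial\in\Der_k(S)$, the composition $\partial\circ\gamma_a^\sharp$ is a derivation from a local ring of $Y$ to $\bar F[[t-a]]$. Hence $\tau_a\theta(\partial)$ lies in the image of $\gamma_a^*T_Y\to\gamma_a^*T_{\A^n}$, a submodule of colength $\ord_{\gamma_a}(J)$.

Suppose $a=0$. Each polynomial $P$ in the ideal of $\beta'$ vanishes in $S$, so that $\sum\frac{\partial P}{\partial x_{ij}}\,\partial(x_{ij})=0$. This ideal is extended from a prime of height $e(\beta')$ in $k[x_{ij}\mid j<L]$. By the Jacobian criterion, we obtain $e(\beta')$ independent linear conditions on $\theta(\partial)$ modulo $t^L$.

Theorem~\ref{t:index} now gives
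\[
e(\beta)-\dim S\ge e(\beta')+\sum_{a\ne0}\ord_{\gamma_a}(J).
\]
Substitute $J=D_\omega-\frac1r\dv(g)$, and note that $\sum_{a\ne0}\ord_{\gamma_a}(g)=\ord_\alpha(g)-\ord_{\alpha'}(g)$ by \eqref{eq:count}. The assertion follows from \eqref{eq:weight}.
\end{proof}

In the other direction, vector fields on $X$ produce derivations on each irreducible component of the formal neighborhood. Observe that a wedge $\Phi$ deforming $\alpha$ induces a local homomorphism $\hO_\alpha\to K[[s]]$.

\begin{proposition}\label{p:lower}
Assume that $X$ is normal and that $\omega$ generates $\cO_X(rK_X)$. There is an integer $b$, depending only on $X$, with the following property. If $\alpha$ is stable, $\Phi$ is a wedge deforming $\alpha$, and $\fp$ is a minimal prime of $\hO_\alpha$ contained in the kernel of $\hO_\alpha\to K[[s]]$, then
\[
\dim(\hO_\alpha/\fp)\ge w_\omega(\alpha)-b\ct(\Phi).
\]
\end{proposition}

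\begin{proof}
Set $S=\hO_\alpha/\fp$ and $T=\Der_k(\cO(X))$, and let $\hat\gamma^\sharp\colon\cO(X)\to\hO_\alpha[[t]]$ be the natural map. For $\xi\in T$ and $u\in\hO_\alpha[[t]]$, the rule $h\mapsto u\,\hat\gamma^\sharp(\xi h)$ is a derivation $\cO(X)\to\hO_\alpha[[t]]$. By the universal property of $X_\infty$, applied to the dual numbers over $\hO_\alpha$, it corresponds to a derivation $\cO(X_\infty)\to\hO_\alpha$. The latter extends to $\cO_\alpha$, and by continuity to $\hO_\alpha$. Derivations of a Noetherian $\Q$-algebra preserve its minimal primes \cite{Sei67}, so we get a derivation of $S$. Its image under $\theta$ is $(u\,\gamma^\sharp(\xi x_i))_i$.

It follows that $\coker\theta$ is a quotient of $M\otimes_{\cO(X)}S[[t]]$, where $M$ is the cokernel of the map $T\to\cO(X)^n$ sending $\xi$ to $(\xi x_i)_i$. The Fitting ideal $\ff$ of $M$ is generated by the determinants $\det(\xi_lx_i)$ with $\xi_1,\dots,\xi_n\in T$. It is nonzero and $\alpha$ is dominant, so $M\otimes S[[t]]$ is killed by a distinguished polynomial. Its rank over $S$ is at most the dimension of its fiber at $S\to K((s))$. By Theorem~\ref{t:index} and \eqref{eq:rank},
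\[
e(\beta)-\dim S\le\sum_a\ord_{\Phi_a}(\ff).
\]

Let $\fb$ be the ideal generated by the functions
\[
\bigl\langle\omega,(\xi_1\wedge\dots\wedge\xi_n)^r\bigr\rangle=g\det(\xi_lx_i)^r .
\]
These are regular on $X_\sm$, hence on $X$, and have no common zero on $X_\sm$. Therefore $\fb\supset\fs^{b}$ for some $b$. Along every dominant arc we have $r\ord(\ff)=\ord(\fb)-\ord(g)$. Using \eqref{eq:count}, we get
\[
\sum_a\ord_{\Phi_a}(\ff)\le b\ct(\Phi)-\tfrac1r\ord_\alpha(g),
\]
and we conclude by \eqref{eq:weight}.
\end{proof}

\section{Semicontinuity and the upper bound}

The next theorem is the analogue for $\lambda$ of the semicontinuity of embedding dimension proved in \cite[Theorem~10.1]{CdFD24}. The idea of comparing canonical divisors along a wedge comes from \cite{dFD16}.

\begin{theorem}\label{t:upper}
Let $X$ be a variety and $\alpha\in X_\infty$ a stable point.
\begin{enumerate}
\item If $\alpha'$ specializes to $\alpha$, then $\lambda(\alpha)\ge\codim(\alpha,\alpha')+\lambda(\alpha')$.
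\item We have $\dim\hO_\alpha\le\dim\cO_\alpha\le\lambda(\alpha)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{t:stable}(1), it suffices to prove (1) when $\codim(\alpha,\alpha')=1$. We may assume that $X$ is affine. Let $\mathfrak q\subset\cO_\alpha$ be the ideal of $\alpha'$. If $\hO_\alpha/\mathfrak q\hO_\alpha$ were Artinian, we would have $\fm_\alpha^j\subset\mathfrak q+\fm_\alpha^{j+1}$ for some $j$. As $\fm_\alpha$ is finitely generated, Nakayama's lemma would give $\fm_\alpha^j\subset\mathfrak q$, which is false. So this ring has a quotient domain $S$ of positive dimension. The kernel of $\cO_\alpha\to S$ contains $\mathfrak q$ and differs from $\fm_\alpha$, hence equals $\mathfrak q$.

Choose $r$ so that $rK_{X^\can}$ is Cartier and globally generated, and a global section $\omega$ which does not vanish at the center of $\alpha$ on $X^\can$. On a resolution $Y\to X^\can$ we have $D_\omega\ge K_{Y/X^\can}\ge0$, and the first two divisors agree near the center of $\alpha_Y$. Thus $w_\omega(\alpha)=\lambda(\alpha)$ and $w_\omega(\alpha')\ge\lambda(\alpha')$. Proposition~\ref{p:upper} yields $1\le\dim S\le\lambda(\alpha)-\lambda(\alpha')$, proving (1).

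Since $\lambda\ge0$, part (1) implies $\dim\cO_\alpha\le\lambda(\alpha)$. For the other inequality, let $\fp\subset\hO_\alpha$ be a prime with $\dim\hO_\alpha/\fp=d>0$, and pick $h\in\fm_\alpha$ outside $\fp$. There is a prime $\fp'\supset\fp+(h)$ with $\dim\hO_\alpha/\fp'=d-1$, and $\fp$ and $\fp'$ have different contractions to $\cO_\alpha$. Iterating gives a chain of length $\dim\hO_\alpha$ in $\cO_\alpha$.
\end{proof}

\section{Subadditivity of the defect}\label{s:defect}

The goal of this section is to show that smoothings can be constructed in stages: one may first break an arc into several germs, and then deform each of them separately.

\begin{theorem}\label{t:subadd}
If $\Phi$ is a wedge deforming a nondegenerate arc $\alpha$, then
\[
\delta(\alpha)\le\sum_a\delta(\Phi_a).
\]
\end{theorem}

The proof takes place on a scheme of finite type, a variant of the one used in \cite{Dri02}. We may assume that $X\subset\A^{n+p}$ is affine, with ideal $I_X$. Since $\alpha(\eta)$ is a smooth point, we can choose coordinates $(x,y)$, elements $P=(P_1,\dots,P_p)$ of $I_X$, and a polynomial $h$ not vanishing at $\alpha(\eta)$, such that
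\[
hI_X\subset(P_1,\dots,P_p)\qquad\text{and}\qquad\det(\partial P/\partial y)\text{ divides }h .
\]
Note that $X$ is smooth where $h\ne0$, so $h|_X\in\fs$.

\begin{lemma}\label{l:newton}
Let $A$ be a $k$-algebra which is complete with respect to a nonzerodivisor $q$. Suppose that $(x,y_0)\in A^{n+p}$ reduces to a point of $X(A/q^3)$ and that $h(x,y_0)A=qA$. Then there is a unique $y\equiv y_0\bmod q^2$ such that $(x,y)\in X(A)$.
\end{lemma}

\begin{proof}
Let $M$ be the matrix $\partial P/\partial y$ at $(x,y_0)$. Its determinant divides $q$, so there is a matrix $M'$ with $MM'=M'M=q\cdot\mathrm{id}$. We have $P(x,y_0+q^2w)=q^3P_0+q^2Mw+q^4G(w)$, with $P_0\in A^p$ and $G$ polynomial. This vanishes if and only if $w=-M'P_0-qM'G(w)$, an equation with a unique solution. For the resulting $y$, the element $h(x,y)$ still generates $qA$ and is a nonzerodivisor. Hence all of $I_X$ vanishes at $(x,y)$.
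\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:subadd}]
Let $\ell=\ord_\alpha(h)$, which we may assume is positive. Let $H$ be the scheme of finite type whose $R$-points are the pairs $(q,\xi)$ such that $q\in R[t]$ is monic of degree $\ell$, $\xi\in X(R[t]/(q^3))$, and $h(\xi)$ generates the ideal $(q)$. The function
\[
(q,\xi)\mapsto\dim_KK[t]/(q,\xi^\sharp(\fs))
\]
on field-valued points is the fiber dimension of a coherent sheaf. So the locus $H^\circ\subset H$ where it is at most $\sum_a\delta(\Phi_a)$ is open.

By Weierstrass preparation, $\Phi^\sharp(h)$ is a unit times a distinguished polynomial $q$, and $(q,\Phi\bmod q^3)$ is a $K[[s]]$-point of $H$. Its special point is $z=(t^\ell,\alpha\bmod t^{3\ell})$. Its geometric generic point $z'$ is given by truncating the germs $\Phi_a$ at the roots of $q$.

For each root $a$, choose a wedge $\Psi_a\colon\Spec K'[[s',t-a]]\to X$ deforming $\Phi_a$ with contact $\delta(\Phi_a)$, all over a common field $K'$. Write $\Psi_a^\sharp(h)$ as a unit times a polynomial $q_a$ which is distinguished in $t-a$. The $q_a$ are pairwise comaximal in $K'[[s']][t]$. Hence $\prod q_a$ and the reductions $\Psi_a\bmod q_a^3$ define a $K'[[s']]$-point of $H$. Its special point is $z'$. Its generic point lies in $H^\circ$, by \eqref{eq:rank} and because $h|_X\in\fs$. So $z'$, and therefore $z$, lies in the closure of $H^\circ$.

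We may take $K$ algebraically closed. By choosing a curve in $H_K$ through $z$, we find a $K[[s]]$-point $(\tilde q,\xi)$ of $H$ with special point $z$ and generic point in $H^\circ$. The polynomial $\tilde q$ is distinguished. Lift $\xi$ to $(x,y_0)\in K[[s,t]]^{n+p}$, and correct the lift by a multiple of $\tilde q^3$ so that it reduces to $\alpha$ modulo $s$. Lemma~\ref{l:newton} gives a wedge $(x,y)$ on $X$, whose special arc is $\alpha$ by the uniqueness in the lemma over $K[[t]]$. This wedge agrees with $\xi$ modulo $\tilde q$, so its contact is at most $\sum_a\delta(\Phi_a)$.
\end{proof}

We close the section with two lemmas that reduce smoothing arcs to smoothing valuations.

\begin{lemma}\label{l:valuation}
If one arc inducing a divisorial valuation $v$ is smoothable, then so is every arc inducing a positive multiple of $v$.
\end{lemma}

\begin{proof}
Substituting $t^j$ for $t$ in a wedge of contact zero shows that some arc inducing $jv$ is smoothable. It is therefore enough to compare arcs with the same valuation $v=d\ord_E$. Write the completion of the valuation ring as $\kappa[[x]]$ with $k\subset\kappa$, and let $\alpha_0$ be the $\kappa$-valued arc given by $x\mapsto t^d$.

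An arc inducing $v$, defined over an algebraically closed field $K$, gives a local homomorphism $\kappa[[x]]\to K[[t]]$. The image of $\kappa$ lies in a coefficient field, and the image of $x$ is the $d$-th power of a uniformizer. Up to a $k$-automorphism of $K[[t]]$, the arc is thus a base change of $\alpha_0$. Such an automorphism extends to $K[[t]][[s]]$ and transports wedges of contact zero. Taking $K$ large enough, we see that the arc is smoothable if and only if $\alpha_0$ is.
\end{proof}

In the situation of the lemma we say that $v$ is \emph{smoothable}. This is automatic if the center of $v$ lies in $X_\sm$.

\begin{lemma}\label{l:general}
Let $\rho\colon V\to X$ be a dominant morphism from a smooth variety of dimension $n$. Suppose that, for every prime divisor $G\subset V$, the restriction of $\ord_G$ to $k(X)$ is smoothable. Then every nondegenerate arc on $X$ which factors through $\rho$ is smoothable.
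\end{lemma}

\begin{proof}
Let $\alpha$ be a $K$-valued arc on $V$ with $\rho\circ\alpha$ nondegenerate, and choose \'etale coordinates $x_1,\dots,x_n$ near $\alpha(0)$. Adjoin indeterminates $c_1,\dots,c_n$ to $K$, and let $\Phi$ be the wedge on $V$ deforming $\alpha$ with coordinates $\alpha^\sharp(x_i)+sc_i$. The derivations $\partial_i=\partial/\partial c_i$ satisfy
\[
\partial_i\Phi_a^\sharp(g)=s\,\Phi_a^\sharp(\partial g/\partial x_i)
\]
for every germ $\Phi_a$ and every function $g$ regular at its center $y$.

Let $g_1,\dots,g_m$ be regular parameters of $\cO_{V,y}$, and write $\Phi_a^\sharp(g_l)=(t-a)u_l$. Reducing the identity modulo $t-a$ gives
\[
s\,\frac{\partial g_l}{\partial x_i}(y)=-\partial_i(a)\,u_l(a).
\]
The matrix on the left has rank $m$. Hence $m\le1$, and if $m=1$ then $u_1$ is a unit. In other words, $\Phi_a$ is either centered at the generic point of $V$ or induces $\ord_G$ for a prime divisor $G$. All germs of $\rho\circ\Phi$ are therefore smoothable, and Theorem~\ref{t:subadd} applies.
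\end{proof}

\section{Smoothing arcs on klt varieties}\label{s:klt}

By a \emph{good resolution} of a normal variety $X$ we mean a projective resolution $\mu\colon Y\to X$ which is an isomorphism over $X_\sm$, and such that $\mu^{-1}(\Sing X)$ is a simple normal crossing divisor. This section is devoted to the following result.

\begin{theorem}\label{t:smoothing}
Let $X$ be a klt variety and $Y\to X$ a good resolution with exceptional divisors $E_i$. There are integers $N\ge1$ and $C_0$ such that every nondegenerate arc $\alpha$ satisfies $\delta(\alpha)\le C_0$, and $\delta(\alpha)=0$ if $N$ divides $\ord_\alpha(E_i)$ for all $i$.
\end{theorem}

We first treat the exceptional divisor of a plt blow-up in Proposition~\ref{p:plt}, then each $E_i$ in Proposition~\ref{p:mmp}, and finally arbitrary arcs. The global input is the next theorem, whose statement is insensitive to the ground field by the Lefschetz principle.

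\begin{theorem}[{\cite[Theorem~1.1]{Xu26}}]\label{t:xu}
Let $Z$ be a klt Fano variety of positive dimension over an algebraically closed field of characteristic zero. There is a nonconstant morphism $f\colon\PP^1\to Z_\sm$ such that $f^*T_Z$ is globally generated.
\end{theorem}

\begin{proposition}\label{p:plt}
Let $X$ be klt, and let $W\to X$ be a projective birational morphism whose exceptional locus is a reduced divisor $E$. Assume that $(W,E)$ is plt and that $-E$ is $\Q$-Cartier and ample over $X$. Then, for each component $E'$ of $E$, some multiple of $\ord_{E'}$ is smoothable.
\end{proposition}

\begin{proof}
We may assume that $X$ is affine. Choose functions $x_1,\dots,x_c$ on $X$ which restrict to a transcendence basis on the center of $E'$, and pass to the geometric generic fiber of $X\to\A^c$. The hypotheses are preserved, and the smooth locus of the fiber maps to $X_\sm$. So we may assume that the center is a closed point. The components of $E$ are disjoint because $(W,E)$ is plt, and they have disjoint images because the fibers of $W\to X$ are connected. After shrinking $X$ we have $E=E'$.

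Let $\fa_i=\{g\in\cO(X)\mid\ord_E(g)\ge i\}$, and consider the finitely generated graded rings
\[
\cR=\bigoplus_{i\in\Z}\fa_iu^{-i},\qquad R=\cR/(u)=\bigoplus_{i\ge0}\fa_i/\fa_{i+1}.
\]
The morphism $u\colon\cX=\Spec\cR\to\A^1$ is flat, with fiber $X$ over $1$ and fiber $X_0=\Spec R$ over $0$. The variety $X_0$ is the affine orbifold cone over the log Fano pair $(E,\mathrm{Diff}_E(0))$. It is klt, and the projective cone $Z=\Proj R[z]$, where $\deg z=1$, is a klt Fano variety containing $X_0$ as the open set $z\ne0$. For these facts see \cite[Section~2.4]{LX20} and \cite[Section~2.4]{LZ22}.

\smallskip\noindent\emph{Step 1: a homogeneous wedge on the cone.}
Let $\widetilde U$ be the set of points of $(X_0)_\sm\times\A^1$ with trivial stabilizer in $\G_m$. It is a $\G_m$-torsor over a smooth open set $U\subset Z$. The degrees occurring in the domain $R$ generate $\Z$, so the action is free at the generic point of $z=0$. Hence $Z\setminus U$ has codimension at least two.

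A general deformation of the free curve given by Theorem~\ref{t:xu} lies in $U$ \cite[II.3.7]{Kol96}. Taking the generic deformation, we get a free curve $f\colon\PP^1_K\to U$ which sends $[0:1]$ to the generic point of $Z$. If $d=\deg f^*\cO(1)>0$, then $f$ lifts to a morphism $\A^2_K\setminus\{0\}\to\widetilde U$ that is equivariant for $\lambda\mapsto\lambda^d$. Normalize the lift so that $z=1$ at $(0,1)$, and project to $X_0$. We obtain
\[
\phi\colon\A^2_K\setminus\{0\}\to(X_0)_\sm,\qquad\phi^\sharp(R_i)\subset K[s,t]_{di},
\]
such that $\phi(0,1)$ is the generic point of $X_0$.

The equivariant bundle $\phi^*T_{X_0}$ descends to a bundle $\cV$ on $\PP^1_K$. It is a direct summand of the bundle descended from $T_{\widetilde U}$, which is an extension of $f^*T_U$ by $\cO$. Thus $\cV$ is nef, and $H^1(\cV(j))=0$ for all $j\ge0$.

\smallskip\noindent\emph{Step 2: lifting to $X$.}
Give $\varepsilon$ degree $-1$. We extend $\phi$, by induction on $j$, to equivariant morphisms
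\[
(\A^2_K\setminus\{0\})\times\Spec k[\varepsilon]/(\varepsilon^{j+1})\to\cX
\]
pulling $u$ back to $\varepsilon^d$. On the chart $s\ne0$ an equivariant morphism is the same as a morphism from the slice $s=1$, and similarly for $t$. Since $\cX\to\A^1$ is smooth along $(X_0)_\sm$, an extension exists on each chart. The two extensions differ by a section of $\cV(j)$ on the overlap, so they can be made to agree because $H^1(\cV(j))=0$.

Regular functions extend across the origin of $\A^2_K$. In the limit we therefore get a homomorphism $\cR\to K[s,t][[\varepsilon]]$ which sends $u$ to $\varepsilon^d$, and sends $\cR_i$ to series whose coefficient of $\varepsilon^j$ is a form of degree $di+j$. Setting $\varepsilon=1$ gives $\Phi^\sharp\colon\cO(X)=\cR/(u-1)\to K[[s,t]]$. For $g\in\fa_i$ with class $\bar g\in R_i$, we have
\[
\Phi^\sharp(g)=\phi^\sharp(\bar g)+\text{terms of degree}>di .
\]
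As $\phi(0,1)$ is the generic point, the special arc of $\Phi$ induces $d\ord_E$.

The non-smooth locus of $\cX\to\A^1$ is cut out by homogeneous elements $gu^{-i}$, and each such $g$ belongs to $\fs$. Since $\phi$ avoids this locus, the corresponding forms $\phi^\sharp(\bar g)$ have no common zero outside the origin. The nonzero ones are initial forms of elements of $\Phi^\sharp(\fs)$. Hence $\Phi^\sharp(\fs)$ generates an ideal of finite colength, and $\ct(\Phi)=0$.
\end{proof}

\begin{proposition}\label{p:mmp}
In the setting of Theorem~\ref{t:smoothing}, each $\ord_{E_i}$ has a smoothable multiple.
\end{proposition}

\begin{proof}
We may assume that $X$ is affine. Let $E=\sum E_i$. We have $K_Y+E\equiv_X\sum a_iE_i$ with all $a_i>0$. For small $\epsilon>0$, the pair $(Y,\sum(1-\epsilon a_i)E_i)$ is klt, and its log canonical divisor is numerically $(1-\epsilon)(K_Y+E)$ over $X$. By \cite{BCHM10}, there is thus a $(K_Y+E)$-minimal model program over $X$ which terminates. All pairs occurring in it are $\Q$-factorial and dlt \cite[Corollary~3.44]{KM98}. By the negativity lemma, it contracts every $E_i$.

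Number the divisors in the order in which they are contracted. We argue by descending induction on $j$, and fix $m\ge1$ such that $m\ord_{E_i}$ is smoothable for all $i>j$.

Let $W\to W'$ be the step contracting $E_j$, and let $D\subset W$ and $D'\subset W'$ be the transforms of $\sum_{i>j}E_i$. The pair $(W,E_j+(1-\frac1m)D)$ is plt, the pair $(W',(1-\frac1m)D')$ is klt, and $-E_j$ is ample over $W'$. Replace $W'$ by an affine open set meeting the image of $E_j$ on which $rD'=\dv(g)$ for some $r\ge1$. Let $V$ and $\widetilde W$ be the normalizations of $W'$ and $W$ in the cyclic extension $k(X)(g^{1/rm})$.

The cover $V\to W'$ has ramification index $m$ along $D'$ and is unramified along all other divisors. Thus $K_V$ is the pullback of $K_{W'}+(1-\frac1m)D'$. Similarly, if $\widetilde E$ is the reduced preimage of $E_j$, then $K_{\widetilde W}+\widetilde E$ is the pullback of $K_W+E_j+(1-\frac1m)D$. By \cite[Proposition~5.20]{KM98}, $V$ is klt and $(\widetilde W,\widetilde E)$ is plt. Moreover, $\widetilde E$ is the exceptional locus of $\widetilde W\to V$, and it is proportional to the pullback of $E_j$. Proposition~\ref{p:plt} gives a wedge $\Phi$ on $V$ all of whose germs are centered in $V_\sm$, and whose special arc induces a multiple of $\ord_{E_j}$ on $k(X)$.

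Let $\rho\colon V\to X$ be the natural map and $G\subset V$ a prime divisor. The image of $G$ in $W'$ is either some $E_i$ with $i>j$, or a divisor which is not exceptional over $X$. In the first case $\ord_G$ restricts to $m\ord_{E_i}$, and in the second its center lies in $X_\sm$. So Lemma~\ref{l:general} applies to $V_\sm\to X$, and shows that all germs of $\rho\circ\Phi$ are smoothable. By Theorem~\ref{t:subadd}, so is its special arc.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:smoothing}]
By Proposition~\ref{p:mmp} and Lemma~\ref{l:valuation}, there is $N$ such that all the valuations $N\ord_{E_i}$ are smoothable. Let $\alpha$ be a nondegenerate arc, defined over an algebraically closed field. On a neighborhood $Y'$ of the center of $\alpha_Y$, choose \'etale coordinates such that the exceptional divisors meeting $Y'$ are $\{x_i=0\}$ for $i\le p$.

Suppose first that $N$ divides $\ord_\alpha(x_i)$ for $i\le p$. Then $\alpha_Y$ lifts to the smooth cover $V\to Y'$ obtained by extracting $N$-th roots of $x_1,\dots,x_p$. A prime divisor of $V$ either induces some $N\ord_{E_i}$ or has center in $X_\sm$. Hence $\delta(\alpha)=0$ by Lemma~\ref{l:general}.

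In general, write $\alpha^\sharp(x_i)=t^{Nb_i+r_i}u_i(t)$ for $i\le p$, with $0\le r_i<N$ and $u_i$ a unit. Consider the wedge deforming $\alpha_Y$ in which these coordinates are replaced by
\[
t^{r_i}(t-s)^{Nb_i}u_i(t)
\]
and the others are unchanged, and let $\Phi$ be its image in $X$. The germ of $\Phi$ at $s$ is smoothable by the first case, and the germs at $a\ne0,s$ are centered in $X_\sm$. Choose $m$ with $\fs\cO_Y\supset\cO_Y(-m\sum E_i)$. Theorem~\ref{t:subadd} gives
\[
\delta(\alpha)\le\delta(\Phi_0)\le\ord_{\Phi_0}(\fs)\le mnN. \qedhere
\]
\end{proof}

\section{Dimension, embedding codimension and log discrepancies}

We can now prove the results stated in the introduction. In the first two theorems, $Y\to X^\can$ is a good resolution with exceptional divisors $E_i$, and $\pi\colon Y\to X$ is the composition.

\begin{theorem}\label{t:main}
For every variety $X$ there are integers $N\ge1$ and $C\ge0$ such that every stable point $\alpha\in X_\infty$ satisfies
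\[
\lambda(\alpha)-C\le\dim\hO_\alpha\le\dim\cO_\alpha\le\lambda(\alpha).
\]
Both dimensions equal $\lambda(\alpha)$ if $N$ divides $\ord_\alpha(E_i)$ for all $i$, and in particular if $v_\alpha$ takes values in $N\Z$.
\end{theorem}

\begin{proof}
The last two inequalities are Theorem~\ref{t:upper}. Let $\tilde\alpha$ be the lift of $\alpha$ to $X^\can$. By Theorem~\ref{t:stable}(2), $\fm_\alpha$ generates the maximal ideal of the Noetherian ring $\hO_{\tilde\alpha}$. Hence $\dim\hO_\alpha\ge\dim\hO_{\tilde\alpha}$.

Cover $X^\can$ by finitely many affine open sets, on each of which a multiple of the canonical divisor is generated by a form $\omega$. Let $b$ be the largest of the integers given by Proposition~\ref{p:lower} for these sets. On a set containing the center of $\tilde\alpha$ we have $D_\omega=K_{Y/X^\can}$, so $w_\omega(\tilde\alpha)=\lambda(\alpha)$. Applying the proposition to a wedge of minimal contact, we find
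\[
\dim\hO_\alpha\ge\lambda(\alpha)-b\,\delta(\tilde\alpha).
\]
Since $X^\can$ is klt, Theorem~\ref{t:smoothing} finishes the proof, with $C=bC_0$.
\end{proof}

\begin{remark}
Suppose that $X^\can$ has a proper birational crepant model $X'$ which is normal and locally a complete intersection, as is the case when $\dim X\le2$. Then $a^{\mathrm{MJ}}_v(X')=a_v(X^\can)$, and the lower bound of \cite[Theorem~11.5]{CdFD24} on $X'$ meets our upper bound. One can then take $N=1$ and $C=0$.
\end{remark}

\begin{example}\label{e:veronese}
Let $X=\A^3/\{\pm1\}$, and let $v$ be given by the blow-up of the singular point. Then $X=X^\can$ and $a_v(X)=3/2$. By Theorem~\ref{t:upper}, $\dim\cO_{\alpha_v}=1$. So neither $N$ nor $C$ can be removed from the theorem.
\end{example}

\begin{corollary}\label{c:char}
Let $X$ be a quasi-projective variety.
\begin{enumerate}
\item A prime divisor $E$ over $X$ appears on a relative minimal model if and only if $\dim\cO_{\alpha_{q\ord_E}}=q$ for all $q\ge1$.
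\item If $X$ is normal and $\Q$-Gorenstein, then it is canonical if and only if $\dim\cO_{\alpha_v}\le a_v(X)$ for all $v$.
\end{enumerate}
\end{corollary}

\begin{proof}
A relative minimal model is terminal and crepant over $X^\can$, so $E$ appears on it if and only if $a_{\ord_E}(X^\can)=1$. The generic point of $X_\infty$ and the points $\alpha_{j\ord_E}$ for $1\le j\le q$ form a chain of length $q$. Thus (1) follows from Theorem~\ref{t:main}.

If $X$ is canonical, then $X=X^\can$ and the inequality in (2) holds by Theorem~\ref{t:main}. Conversely, the inequality for $Nv$ gives $a_v(X)\ge a_v(X^\can)\ge1$ for all $v$.
\end{proof}

Recall that the embedding codimension of a local ring $(A,\fm)$ is the height of the kernel of $\operatorname{Sym}(\fm/\fm^2)\to\operatorname{gr}(A)$ \cite{CdFD22}.

\begin{theorem}\label{t:ecodim}
Let $N$ and $C$ be as in Theorem~\ref{t:main}, and let $\alpha\in X_\infty$ be either stable, or nondegenerate and $k$-rational. Then
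\[
\nu(\alpha)\le\ecodim\cO_\alpha\le\nu(\alpha)+C,
\]
and the first inequality is an equality if $N$ divides $\ord_\alpha(E_i)$ for all $i$.
\end{theorem}

\begin{proof}
If $\alpha$ is stable, then $\ecodim\cO_\alpha=e(\alpha)-\dim\hO_\alpha$. We also have $e(\alpha)=e(\alpha_Y)+\ord_\alpha(\Jac_\pi)=\lambda(\alpha)+\nu(\alpha)$. So the assertion is a restatement of Theorem~\ref{t:main}.

Let $\alpha$ be nondegenerate and $k$-rational. Take $L$ large, and let $\Sigma\subset Y_\infty$ be the cylinder of arcs congruent to $\alpha_Y$ modulo $t^L$. It is an infinite dimensional affine space, and its generic point maps to a stable point $\alpha'\in X_\infty$. All arcs in $\Sigma$ have the same orders along $\Jac_\pi$ and the $E_i$. It therefore suffices to show that $\ecodim\cO_\alpha=\ecodim\cO_{\alpha'}$.

Drinfeld's model of $\alpha$ depends only on a finite truncation of $\alpha$; see \cite{Dri02} or the proof of \cite[Theorem~10.5]{CdFD24}. Hence the embedding codimension is constant on the image of $\Sigma(k)$, which is dense in the closure of $\alpha'$. By a theorem of Chiu \cite{Chi25}, the embedding codimension is constant on a nonempty open subset of any irreducible closed set of $X_\infty$ not contained in $(\Sing X)_\infty$. Applied to the closure of $\alpha'$, this gives the required equality.
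\end{proof}

Theorem~\ref{ti:ecodim} follows, since $\nu$ is independent of the resolution and $\nu(\alpha(t^N))=N\nu(\alpha)$.

\begin{theorem}\label{t:klt}
Let $X$ be a normal $\Q$-Gorenstein variety.
\begin{enumerate}
\item If a divisorial valuation $v$ is smoothable, then $\Spec\hO_{\alpha_v}$ has an irreducible component of dimension $a_v(X)$, and $a_v(X)\ge1$.
\item $X$ is klt if and only if there is $N\ge1$ such that $\alpha(t^N)$ is smoothable for every nondegenerate arc $\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), we may assume that $X$ is affine and that $\omega$ generates $\cO_X(rK_X)$. We compute on a good resolution of $X$, so that $D_\omega$ is supported over $\Sing X$ and $w_\omega(\alpha_v)=a_v(X)$. Let $\Phi$ be a wedge of contact zero deforming $\alpha_v$, and let $S=\hO_{\alpha_v}/\fp$ be as in Proposition~\ref{p:lower}. That proposition gives $\dim S\ge a_v(X)$.

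The finite $S$-module $S[[t]]/\gamma^\sharp(\fs)S[[t]]$ has zero fiber at $S\to K((s))$, and hence has rank zero. By \eqref{eq:rank}, all germs $\gamma_a$ are centered in $X_\sm$, so they do not meet $D_\omega$. This includes $\gamma_0$, so the point $\alpha'$ that it defines satisfies $w_\omega(\alpha')\ge0$. Proposition~\ref{p:upper} now gives $\dim S\le a_v(X)$. If the center of $v$ lies in $\Sing X$, then $\alpha'\ne\alpha_v$, and therefore $a_v(X)=\dim S\ge1$. Otherwise $a_v(X)\ge1$ is clear.

If $X$ is klt, the condition in (2) holds by Theorem~\ref{t:smoothing}. Conversely, the condition implies that $Nv$ is smoothable for every $v$, and then $a_v(X)\ge1/N>0$ by (1).
\end{proof}

\end{document}
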